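\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\BB}{\mathrm{BB}}
\newcommand{\bs}{\setminus}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}
\title{Baily--Borel compactifications for arbitrary local systems}
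\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bakker, Filipazzi, Mauri and Tsimerman showed that the period image of an integral variation of Hodge structures has a projective compactification with Borel's extension property. We construct such a compactification for every normal variety with a polarizable complex variation whose period map has discrete fibers. The monodromy need not be integral, discrete, or quasi-unipotent at infinity. It is even enough to have a local system that is not virtually solvable on any curve. The main step extends the Shafarevich morphism of a semisimple local system with quasi-unipotent local monodromy across the boundary, and determines exactly which curves the extension contracts.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Baily--Borel compactifications without a lattice}

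Let $Y$ be a variety with a polarizable variation of Hodge structures whose period map $\widetilde Y\to\mathbb D$ has discrete fibers. If the variation is integral, Bakker--Filipazzi--Mauri--Tsimerman \cite[Theorems 1.1 and 1.2]{BFMT} construct a projective compactification of $Y$ to which all morphisms from complements of normal crossing divisors extend. It is polarized by the Griffiths bundle, and they observe that this bundle need not be semiample in the absence of a lattice \cite[\S4.2]{BFMT}. We show that for normal $Y$ the compactification exists anyway, under a hypothesis that is purely topological.

\begin{thm}\label{main1}
Let $Y$ be a normal variety that carries one of the following:
\begin{enumerate}
\item[(a)] a polarizable complex variation of Hodge structures whose period map has discrete fibers;
\item[(b)] more generally, a complex local system whose pullback along any nonconstant morphism from a smooth connected curve has monodromy that is not virtually solvable.
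\end{enumerate}
Then $Y$ has a normal projective compactification $\overline Y$ such that, for every log smooth pair $(\Theta,D_\Theta)$, every morphism $\Theta\bs D_\Theta\to Y$ extends to $\Theta\to\overline Y$. The compactification is functorial for all morphisms between such varieties.
\end{thm}

Unlike in the integral case, normality cannot be omitted, even in (a); see Example \ref{eg:normal}.

\subsubsection{The contraction and its polarization}
Let $(X,D)$ be a projective log smooth pair and $V$ a local system on $X\bs D$ with quasi-unipotent local monodromy. We call a curve in $X$ \emph{null} if the nearby cycles of $V$ along its generic part have virtually unipotent monodromy (Definition \ref{def:null}). Theorem \ref{main1} is deduced from the following.

\begin{thm}\label{main2}
Let $(X,D)$ and $V$ be as above.
\begin{enumerate}
\item There is a unique fibration $X\to X_V^{\BB}$ onto a normal projective variety that contracts exactly the null curves.
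\item If the local monodromy is unipotent, this fibration is defined by a semiample line bundle $L\otimes\kappa^*A$. Here $L$ is the Griffiths bundle of an auxiliary complex variation on $X\bs D$, the morphism $\kappa$ maps $X$ to a finite quotient of an abelian variety, and $A$ is ample.
\end{enumerate}
\end{thm}

For an integral variation with unipotent local monodromy, the null curves are those of Griffiths degree zero, so (1) gives the contraction of \cite{BFMT}. For other variations the polarization has to be changed: the Griffiths bundle of $V$ can fail to be semiample even when the monodromy is discrete (Example \ref{eg:discrete}).

\subsubsection{Past work}
The arithmetic locally symmetric case is due to Baily--Borel \cite{BB} and Borel \cite{Bor}. Nonarithmetic ball quotients were compactified by Siu--Yau \cite{SY}, and Mok \cite{Mok} proved that the compactifications are projective. For integral variations, \cite{BFMT} builds on the boundary analysis of Green--Griffiths--Robles \cite{GGR}. Hu--Liu--Shen \cite{HLS} have since proved the semiampleness theorems of \cite{BFMT} without o-minimality, again for integral variations. We use their semiampleness criterion.

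For local systems without a lattice, much is known in the interior. Shafarevich morphisms were constructed by Eyssidieux \cite{Eys} on projective varieties, following work of Katzarkov \cite{Kat} and Zuo, and by Brunebarbe \cite{Bru} and Deng--Yamanoi \cite{DY} on open ones. Bakker--Brunebarbe--Tsimerman \cite[Theorem 1.3]{BBT} proved that they are algebraic, with quasiprojective target in the semisimple case. In case (a), Deng \cite{Deng} proved that holomorphic maps from punctured polydisks to $Y$ extend meromorphically. We know of no earlier construction in this generality of a compactification on which the indeterminacy disappears.

\subsubsection{Applications}
If $V$ is semisimple, a curve meeting $X\bs D$ is null exactly when $V$ has finite monodromy on its normalization. Theorem \ref{main2} therefore extends the Shafarevich morphism to $X$. We also obtain Borel's theorem in its analytic form.

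\begin{cor}\label{borel}
In case (a) of Theorem \ref{main1}, every holomorphic map $(\Delta^*)^k\times\Delta^l\to Y$ extends to a holomorphic map $\Delta^{k+l}\to\overline Y$.
\end{cor}

This applies in particular to any normal variety with a quasifinite period map to $\Gamma\backslash\mathbb D$, where $\Gamma$ is an arbitrary torsion-free discrete group.

\subsection{Proof outline}
In \cite{BFMT} the lattice makes the fibers of the boundary period maps algebraic, bounds chains of such fibers, and makes the Griffiths bundle torsion on them. We recover these three properties as follows.
\begin{enumerate}
\item We construct $\kappa$ so that the relevant local systems have integral traces near each fiber of $\kappa$, including fibers in $D$. We then deform a Galois-stable family of local systems to variations and take their sum $H$. This follows the strategy of \cite{Eys}. The added point is to choose the summands with local monodromy as degenerate as possible, so that \emph{each weight-graded piece} of $H$ has traces in $\Z$ along the fibers of $\kappa$.
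\item A chain of null curves between generic points of a subvariety gives an element commensurating the monodromy group of that subvariety. By (1), these elements act discretely on the monodromy algebra. This bounds the chains.
\item The Griffiths bundle of $H$ is flat near each equivalence class, and its monodromy takes values in algebraic units. Conjugating $X$ and the Higgs bundle by automorphisms of $\C$ shows that these units are roots of unity.
\item Theorem \ref{main2} follows. For Theorem \ref{main1} we apply it to all local systems with quasi-unipotent local monodromy, which are Zariski dense by Esnault--Kerz \cite{EK}.
\end{enumerate}

\subsection{Paper outline}
Section \ref{sec:prelim} states the results we quote. Sections \ref{sec:aux}, \ref{sec:quot} and \ref{sec:semi} carry out steps (1), (2) and (3), and Theorem \ref{main2} is proved at the end of \S\ref{sec:semi}. Section \ref{sec:BB} contains the compactifications and the examples. The appendix gives a proof of the semiampleness criterion in the form we use.

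\subsection*{Notation}
Varieties are irreducible, separated and defined over $\C$. A log smooth pair is a smooth variety with a simple normal crossing divisor. A fibration is a proper morphism $f$ with $f_*\cO=\cO$. A \emph{variation} is a polarizable complex variation of Hodge structures, placed in weight $0$. Unless stated otherwise, $(X,D)$ is a projective log smooth pair and $U=X\bs D$.

\section{Hodge-theoretic preliminaries}\label{sec:prelim}

\subsection{Links and null curves}
Let $X^{\log}\to X$ be the real oriented blowup along the components of $D$. The inclusion $U\subset X^{\log}$ is a homotopy equivalence, so local systems on $U$ extend to $X^{\log}$. For a connected algebraic subset $S\subset X$, write $S^{\log}$ for its preimage. We call the image of $\pi_1(S^{\log})$ in $\pi_1(U)$ the \emph{link group} of $S$. If $S$ is closed and $T$ is a regular neighborhood of it, then $S^{\log}$ is homotopy equivalent to $T\bs D$.

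\begin{defn}\label{def:null}
Let $V$ be a local system on $U$ with quasi-unipotent local monodromy. Let $c:C\to X$ be a morphism from a smooth connected projective curve, and choose a dense open $C^\circ\subset C$ mapping into one stratum of $(X,D)$. We say that $c$ is \emph{null} if $V$ has virtually unipotent monodromy on $C^{\circ,\log}:=C^\circ\times_XX^{\log}$. A curve in $X$ is null if its normalization is.
\end{defn}

Equivalently, the semisimplification of $V$ on $C^{\circ,\log}$ has finite monodromy. Constant maps are null, and nullity is unaffected by finite covers of $C$.

\begin{lem}\label{lem:funct}
Let $f:(X',D')\to(X,D)$ be a holomorphic map from a complex manifold with a simple normal crossing divisor, with $f^{-1}(D)\subset D'$. Then $c:C\to X'$ is null for $f^*V$ if and only if $f\circ c$ is null for $V$.
\end{lem}
\begin{proof}
After shrinking $C^\circ$, the map $f$ induces a map between two principal torus bundles over $C^\circ$. The fundamental group of the target is generated by the image of that of the source and by that of a fiber. The latter is central and acts quasi-unipotently.
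\end{proof}

\subsection{Non-abelian Hodge theory}
Suppose the local monodromy of $V$ is unipotent. For $x\in X$ let $N_i$ be the monodromy logarithms of the branches of $D$ through $x$, and put $N_x=\sum N_i$. Let $W(x)$ be the weight filtration of $N_x$, centered at $0$. The \emph{type} of $V$ at $x$ is the Jordan type of $N_x$.

\begin{thm}[Simpson, Mochizuki]\label{NAH}
Semisimple local systems $V$ with unipotent local monodromy correspond bijectively to polystable logarithmic Higgs bundles $(E,\theta)$ on $(X,D)$ with nilpotent residues and vanishing rational Chern classes. Moreover:
\begin{enumerate}
\item Variations correspond to graded Higgs bundles. In that case $E$ is $\gr_F$ of the Deligne extension.
\item The local systems $V_t$ corresponding to $(E,t\theta)$, for $0<t\le1$, form a continuous path in the character variety. They have the same type as $V$ at every point. As $t\to0$ the path has a limit point underlying a variation.
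\item Every $N=\sum a_iN_i$ with all $a_i>0$ has weight filtration $W(x)$. For $y$ near $x$, the filtration $W(x)$ is the weight filtration of $N$ relative to $W(y)$.
\item The local system $\gr^WV$ is semisimple on any smooth curve mapping into a stratum.
\end{enumerate}
\end{thm}

The correspondence and (1) are in \cite{Sim90,Moc06,Moc07}. For (2) see \cite{Sim90}, \cite[Chapter 10]{Moc06} and \cite[Theorem 1.12]{BBT}. Parts (3) and (4) are in \cite{Moc02,Moc07}.

\begin{lem}\label{lem:type}
Let $V$ be as in Theorem \ref{NAH}.
\begin{enumerate}
\item If the type of $V$ is constant on a connected algebraic subset $S$, the $W_k$ form local subsystems on $S^{\log}$, and $\gr^WV$ descends to $S$. Each direct summand of $V$ has constant type on $S$.
\item If $\gr^WV$ is unitary on $C^\circ$, the type is constant along all of $C$. In particular, on a null curve the type is constant and $\gr^WV$ has finite monodromy.
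\end{enumerate}
\end{lem}
\begin{proof}
Use the notation of Theorem \ref{NAH}(3). On $\gr_k^{W(y)}$ the filtration $W(x)$ is the weight filtration of $N$ centered at $k$. Hence $\sum k^2\dim\gr_k^W$ is at least as large at $x$ as at $y$. Equality holds if and only if $N$ acts trivially on $\gr^{W(y)}$, and then $W(x)=W(y)$. Each $N_i$ acts trivially on $\gr^{W(x)}$, so (1) follows.

In (2), the local monodromy of $\gr^WV$ at a point of $C\bs C^\circ$ is unitary and unipotent, hence trivial. Its logarithm is induced by some $N$ as above, so the type does not jump there. The last claim follows from Theorem \ref{NAH}(4).
\end{proof}

We also need that the correspondence commutes with graded nearby cycles. This is contained in the limiting mixed twistor theorem, by which the graded pieces form polarizable variations of pure twistor structures.

\begin{thm}[Mochizuki \cite{Moc02,Moc07}]\label{NAHgr}
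Let $V$ correspond to $(E,\theta)$, and let $C\to X$ be a smooth projective curve along which the type is constant. Then $\gr^WV|_C$ is the semisimple local system corresponding to the Higgs bundle $\gr^W(E|_C,\theta)$. On $E$, the filtration $W$ is the weight filtration of the sum of the residues.
\end{thm}

\subsection{Boundary variations and the Griffiths bundle}\label{sec:boundary}
Let $H$ be a variation on $U$ with unipotent local monodromy and Deligne extension $\cH$. We normalize its Griffiths bundle as
\[L=\bigotimes_p(\det\gr_F^p\cH)^{p}.\]
The theory of \cite{Sch,CK,CKS,Kas} applies to the real variation $H\oplus\overline H$ and gives the following.

On each stratum, $\gr^WH$ is a variation; we write $\phi$ for its period map. On the closure of the stratum, $W$ extends to $\cH$ with $\gr_F\gr^W\cH$ locally free, and $\gr^W\cH$ is the Deligne extension of this variation. The filtration induced by $W(x)$ on the fiber of $\gr_F\cH$ at $x$ is the weight filtration of the sum of the residues of the Higgs field.

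Thus $L$ restricts to the Griffiths bundle of $\gr^WH$. It is nef, and it is big on the closure of any subvariety of a stratum on which $\phi$ is immersive. It has degree zero on a curve $C$ if and only if $\phi$ is constant on $C^\circ$. In that case the type is constant on $C$ by Lemma \ref{lem:type}, and the Hodge summands $I^{p,q}\subset\gr^W_{p+q}H$ are unitary local systems on $C$.

\begin{lem}[Griffiths]\label{lem:proper}
Consider a polarized variation on a smooth quasiprojective variety $Z$, with unipotent local monodromy. If its monodromy lies in a discrete group $\Gamma$ of isometries of the polarization, the fibers of $Z\to\Gamma\backslash\mathbb D$ are algebraic.
\end{lem}
\begin{proof}
By \cite[\S9]{Gri}, the map becomes proper once it is extended across the boundary divisors with trivial monodromy. That argument uses only the distance-decreasing property and the proper discontinuity of $\Gamma$. Now apply Chow's theorem to the fibers.
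\end{proof}

A completely reducible matrix group with traces in $\Z$ is discrete, because the trace form on its linear span is nondegenerate.

\subsection{Non-archimedean harmonic maps}

\begin{thm}[\cite{GS,JZ,BDDM}; see also \cite{BBT}]\label{harmonic}
Let $K$ be a $p$-adic field and $\rho:\pi_1(U)\to\GL_r(K)$ a semisimple representation with unipotent local monodromy. After enlarging $K$, there is an equivariant, locally Lipschitz, pluriharmonic map $u$ from $\widetilde U$ to the building of norms on $K^r$. There are also a smooth projective alteration $X'\to X$ and holomorphic one-forms $\eta_i$ on $X'$ such that the pullback by $u$ of the metric of the building is $\sum(\operatorname{Re}\eta_i)^2$ almost everywhere.
\end{thm}

\subsection{A semiampleness criterion}
The following is a case of \cite[Theorem 1.4]{HLS}. A proof is included in Appendix \ref{app}.

\begin{thm}[Hu--Liu--Shen]\label{criterion}
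Let $\Lambda$ be a nef line bundle on a projective variety $X$. Let $\sim$ be the equivalence relation generated by the curves of degree zero. Assume that:
\begin{enumerate}
\item $\sim$ is Zariski closed in $X\times X$;
\item every subvariety on which $\Lambda$ is not big is covered by curves of degree zero;
\item for some $a>0$, the bundle $\Lambda^a$ is trivial on an analytic neighborhood of each equivalence class.
\end{enumerate}
Then $\Lambda$ is semiample.
\end{thm}

\section{The auxiliary variation}\label{sec:aux}

Until \S\ref{sec:proofmain}, $V$ is a local system of rank $r$ on $U$ with unipotent local monodromy. ``Null'' refers to $V$ unless we say otherwise.

\subsection{Albanese reduction}
The next proposition is a form of the Katzarkov--Zuo reduction that includes the boundary.

\begin{prop}\label{prop:kappa}
There is a morphism $\kappa$ from $X$ to a finite quotient of an abelian variety that contracts all null curves and has the following property. Let $\rho:\pi_1(U)\to\GL_r(\overline\Q)$ have unipotent local monodromy, and suppose that every null curve is null for $\rho$. If $\gamma$ lies in the link group of a connected closed set $S$ contracted by $\kappa$, then the eigenvalues of $\rho(\gamma)$ are algebraic integers.
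\end{prop}

\begin{proof}
Consider smooth projective alterations $X'\to X$ on which the preimage of $D$ has simple normal crossings, with a finite group $G$ acting so that $X'/G\to X$ is birational. They are cofinal among all alterations. Let $A'$ be the quotient of the Albanese torsor of $X'$ by the abelian subvariety generated by the null curves of $X'$.

Curves contracted by $X'\to X$ are null by Lemma \ref{lem:funct}. So $X'/G\to A'/G$ factors through a morphism $X\to A'/G$, which contracts all null curves. By noetherianity of $X\times X$, there is a finite product $\kappa$ of these morphisms whose fibers are contracted by all of them.

We may assume that $\rho$ is semisimple, with entries in a number field. Fix a finite place, and take $u$, $X'$ and $\eta_i$ from Theorem \ref{harmonic}, with $X'$ as above.

\emph{Step 1: the $\eta_i$ vanish on every null curve $C\subset X'$.}
Blowing up points, we may assume that $C$ is smooth. Let $D'$ be the boundary and $T$ a regular neighborhood of $C$. By Lemma \ref{lem:type}, the finitely generated group $\rho(\pi_1(T\bs D'))$ is virtually unipotent. It is therefore bounded and fixes a point $o$ of the building.

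The function $d(u,o)$ descends to $T\bs D'$. The $\eta_i$ have no poles, so it is Lipschitz for a smooth metric on $X'$ and extends continuously to $T$. Put $\omega=\sqrt{-1}\sum\eta_i\wedge\bar\eta_i$. Pluriharmonicity gives
\[dd^c\,d(u,o)^2\ge\epsilon\,\omega\]
on $T\bs D'$, for a constant $\epsilon>0$ \cite[\S2]{GS}. Locally this says that a continuous function is plurisubharmonic, so it extends across $D'$ and restricts to $C$. Integrating over $C$ gives $\omega|_C=0$. Thus the $\eta_i$ come from $A'$.

\emph{Step 2: loops near $S$ are short.}
If $S=X$, all $\eta_i$ vanish and $u$ is constant. Otherwise let $S'$ be a connected component of the preimage of $S$. It maps to a point of $A'$, and its link group has finite index in that of $S$. After blowing up, we may assume that $S'$ is a union of components of a simple normal crossing boundary.

A power $\gamma^m$ is then conjugate to the class of a piecewise smooth loop in $S'^{\log}$. The $\eta_i$ vanish along the projection of this loop to $S'$. Pushing the loop slightly into the interior gives loops of arbitrarily small length for $\sum(\operatorname{Re}\eta_i)^2$.

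In both cases a power of $\rho(\gamma)$ has translation length zero on the building, so the eigenvalues of $\rho(\gamma)$ have absolute value one. This holds at every finite place.
\end{proof}

\subsection{Choice of the variation}
Fix an ample line bundle $A$ on the target of $\kappa$.

\begin{prop}\label{prop:H}
There is a variation $H$ on $U$ with unipotent local monodromy such that:
\begin{enumerate}
\item If $S$ is a connected locally closed algebraic subset of a fiber of $\kappa$ on which $H$ has constant type, then every element of $\pi_1(S)$ acts on each $\gr_k^WH$ with characteristic polynomial in $\Z[t]$.
\item Let $L$ be the Griffiths bundle of $H$ and put $\Lambda=L\otimes\kappa^*A$. A curve in $X$ is null if and only if its $\Lambda$-degree is zero.
\end{enumerate}
\end{prop}

\begin{proof}
For each null curve $C$, choose $e_C>0$ such that $V(\gamma)^{e_C}$ is unipotent for all $\gamma\in\pi_1(C^{\circ,\log})$. Let $R_0\subset\operatorname{Hom}(\pi_1(U),\GL_r)$ consist of the representations with unipotent local monodromy that satisfy all of these conditions. It is Zariski closed, invariant under conjugation, defined over $\Q$, and contains $V$. By Burnside's theorem, null curves are null for every $\rho\in R_0$.

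We will use the following fact several times. A closed conjugation-invariant set of representations contains the semisimplifications of its points, and its connected components correspond to those of its closed image in the character variety.

If $\rho\in R_0$ is semisimple, then $\rho_t\in R_0$. Indeed, on a null curve $\gr^W\rho$ has finite monodromy, so its Higgs field is zero. By Theorem \ref{NAHgr}, $\gr^W\rho_t\cong\gr^W\rho$ on that curve.

Let $\gamma$ lie in the link group of a connected subset of a fiber of $\kappa$. By Proposition \ref{prop:kappa}, the coefficients of the characteristic polynomial of $\rho(\gamma)$ are algebraic integers for all $\rho\in R_0(\overline\Q)$. A nonconstant regular function on a variety omits only finitely many values. Therefore:
\begin{itemize}
\item[$(*)$] The characteristic polynomial of $\rho(\gamma)$ is constant on each connected component of $R_0$, and its roots are algebraic integers.
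\end{itemize}

Choose a point $x$ in each stratum and put $\nu(\rho)=\sum_x\sum_{j\ge1}\rk N_x^j$. Let $R_1\subset R_0$ be the set of points that minimize $\nu$ on their connected component. Ranks are lower semicontinuous. Hence $R_1$ is closed, and the type at each $x$ is locally constant on $R_1$. Also, $R_1$ is conjugation-invariant and defined over $\Q$.

For semisimple $\rho\in R_1$, the path $\rho_t$ stays in $R_1$ by Theorem \ref{NAH}(2). So every connected component $\alpha$ of $R_1$ contains a variation $H_\alpha$. Define
\[H=\bigoplus_{\alpha\in\pi_0(R_1)}H_\alpha .\]

We prove (1). Lift the given loop to $\gamma\in\pi_1(S^{\log})$, based over a point $x$. By Lemma \ref{lem:type}(1), each $H_\alpha$ has constant type on $S$, and hence so does every $\rho\in R_1$. Let $R_2\subset R_1$ be the locus where $\rho(\gamma)$ preserves $W(x)$. It is closed, since $W(x)$ varies algebraically on $R_1$. It is conjugation-invariant and defined over $\Q$. By Lemma \ref{lem:type}(1) it contains all semisimple points of $R_1$, so $\pi_0(R_2)=\pi_0(R_1)$.

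On $R_2$, the characteristic polynomial of $\rho(\gamma)$ on $\gr_k^W$ varies continuously and divides the polynomial in $(*)$. It therefore has a constant value $P_\alpha$ on each component. The group $\Aut(\C)$ permutes the components and the $P_\alpha$ compatibly. So $\prod_\alpha P_\alpha$ has rational coefficients, and it lies in $\Z[t]$ by $(*)$.

We prove (2). A null curve is contracted by $\kappa$, and $\gr^WH$ has finite monodromy on it, so it has degree zero. Conversely, suppose $\Lambda\cdot C=0$. Then $C$ lies in a fiber of $\kappa$, and $\gr^WH$ is unitary on $C^\circ$. By (1) its monodromy is discrete, hence finite. So $C$ is null for every $H_\alpha$. Some $H_\alpha$ lies in the same component of $R_0$ as $V$. By $(*)$ the two have the same character on $\pi_1(C^{\circ,\log})$, so $C$ is null.
\end{proof}

We fix $H$, $L$ and $\Lambda$. From now on ``type'' and $\phi$ refer to $H$.

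\section{Quotient spaces}\label{sec:quot}

Let $\sim$ be the equivalence relation on $X$ generated by null curves. Along a chain of null curves, $\kappa$ and the type are constant, and parallel transport preserves the Hodge decomposition of $\gr^WH$.

\begin{prop}\label{prop:closed}
The relation $\sim$ is Zariski closed. Every subvariety on which $\Lambda$ is not big is covered by null curves.
\end{prop}

The proof occupies this section.

\subsection{Stratification}
Let $Z$ be a smooth locally closed subvariety of a stratum. Shrink it so that $\kappa|_Z$ is smooth onto its image and the algebraic foliation $\ker d\kappa\cap\ker d\phi$ has constant rank. On each component of a fiber of $\kappa|_Z$, the variation $\gr^WH$ has discrete monodromy by Proposition \ref{prop:H}(1). So the leaves are algebraic by Lemma \ref{lem:proper}.

If the leaves are points, $L$ is big on the general fiber of $\kappa|_{\overline Z}$, and $\Lambda$ is big on $\overline Z$. Otherwise $\overline Z$ is covered by null curves. This proves the second claim of the proposition.

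A foliation with algebraic leaves is generically given by a morphism. By noetherian induction we obtain a finite partition $X=\bigsqcup Z_i$, and smooth surjections $Z_i\to B_i$ whose fibers are the leaves and through which $\kappa$ factors. Put
\[Q_X=\bigcup_i\overline{Z_i\times_{B_i}Z_i}\subset X\times X .\]
A null curve $C$ lies generically in a leaf, so $C\times C\subset Q_X$. Conversely, the two points of a pair in $Q_X$ lie on a limit of closures of leaves. Such a limit is connected, and the nef bundle $\Lambda$ is numerically trivial on it. So $Q_X$ generates $\sim$. Its iterates are closed, and it suffices to show that they stabilize.

\subsection{Reduction to generic points}
Let $Q$ be the image of $Q_X$ in $B\times B$, where $B=\bigsqcup B_i$. It suffices to show that the iterates $Q^j$ stabilize. On an equivalence class, $\kappa$ is constant and $\phi$ takes only countably many values. So a class has countable image in $B$, and the constructible relation $Q$ has finite fibers.

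We now argue as in \cite[\S3]{BFMT}. The constructible sets $\{b:Q^j(b)\ne Q^{j+1}(b)\}$ decrease with $j$, so their closures stabilize to a set $B_\infty$. It contains every infinite class. Suppose that $B_\infty$ is nonempty.

Choose a countable algebraically closed field $k\subset\C$ over which all these algebraic data are defined. Let $b$ be a $k$-generic point of a component of $B_\infty$ of maximal dimension. Then $b$ lies in all the sets above, so its class is infinite. Every point of this class has the same transcendence degree over $k$ as $b$, and is therefore $k$-generic in a component of $B_\infty$.

Let $k'$ be the algebraic closure of $k(\kappa(b))$. Infinitely many points of the class are $k'$-generic in a single component $B'\subset B_i$ of $B_\infty\cap\kappa^{-1}(\kappa(b))$. Choose a smooth $k'$-subvariety $Z\subset Z_i$ that is \'etale over a dense open subset of $B'$. Then $Z$ lies in a fiber of $\kappa$, the map $\phi$ is immersive on $Z$, and $Z$ contains infinitely many equivalent $k'$-generic points $x_0,x_1,\dots$. We show that this is impossible.

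\subsection{Commensurators}
Let $S$ be the connected component containing $Z$ of the locus in its $\kappa$-fiber where the type is that of $x_0$. Let $\Gamma\subset\Pi$ be the monodromy groups of $\gr^WH$ on $Z$ and on $S$, based at $x_0$. Let $\Gamma'$ be the commensurator of $\Gamma$ in $\Pi$.

Follow a chain of null curves from $x_0$ to $x_n$, using a path that lifts to the normalization of each curve, and return by a path in $Z$. This gives $g_n\in\Pi$ with
\begin{equation}\label{eq:gn}
g_n\phi(\tilde x_0)=\phi(\tilde x_n)
\end{equation}
for a lift $\tilde x_n$ of $x_n$ to the universal cover of $Z$.

We claim that $g_n\in\Gamma'$. View the chain as a string of smooth projective curves mapping to $X$, each with two marked points. Spread it out over a smooth $k'$-variety $M$, so that the end points give morphisms $e_0,e_1:M\to Z$. Both are dominant, because $x_0$ and $x_n$ are generic. All curves in the family have degree zero, so they are null and lie in $S$.

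On each curve $\gr^WH$ has finite monodromy, so there are only finitely many parallel transports between its marked points. The group $\pi_1(M)$ permutes them, and a subgroup of finite index fixes them all. On this subgroup, $g_n$ conjugates the monodromy along $e_0$ to the monodromy along $e_1$. Both images have finite index in $\Gamma$, by dominance. This proves the claim.

Let $\cB\subset\End(\gr^WH_{x_0})$ be the smallest of the linear spans of finite index subgroups of $\Gamma$. It is a semisimple algebra normalized by $\Gamma'$. It is the commutant of the endomorphisms that are flat on a suitable finite cover of $Z$. By the theorem of the fixed part, it defines a subvariation of $\End(\gr^WH)$ on $Z$. This subvariation has three properties.
\begin{itemize}
\item Its polarization $\tr(ab^*)$ is preserved by $\Gamma'$, because $\gamma^*=\gamma^{-1}$ for $\gamma\in\Gamma$.
\item The image of $\Gamma'$ in $\GL(\cB)$ is discrete. Indeed, $\tr(g\gamma g^{-1}\gamma')\in\Z$ for $g\in\Gamma'$ and $\gamma,\gamma'\in\Gamma$, by Proposition \ref{prop:H}(1).
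\item Its period map is immersive. For a tangent vector $v\ne0$, the Higgs field $\theta_v$ of $\gr^WH$ is nonzero and nilpotent. It commutes with the flat endomorphisms, so it lies in $\cB$. It cannot be central there, since $\cB$ is semisimple.
\end{itemize}
By Lemma \ref{lem:proper}, the period map $Z\to\Gamma'\backslash\mathbb D_{\cB}$ has finite fibers. By \eqref{eq:gn}, all the $x_n$ lie in one fiber. This contradiction proves Proposition \ref{prop:closed}.\qed

\section{Semiampleness}\label{sec:semi}

\begin{prop}\label{prop:frame}
There is an integer $a>0$ such that $\Lambda^a$ is trivial on an analytic neighborhood of every equivalence class.
\end{prop}

Let $S$ be a class. It is a connected projective set on which the type is constant, and the Hodge summands $I^{p,q}$ of $\gr^WH$ are local systems on it. Define a character of $\pi_1(S)$ by
\[\chi=\prod_{p,q}(\det I^{p,q})^p .\]
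Since $\kappa^*A$ is trivial near $S$, the proposition follows from the next two lemmas.

\subsection{Flat structures near a class}
The first lemma is due to Green--Griffiths--Robles \cite{GGR} for integral variations. Its proof does not need a lattice.

\begin{lem}
On a neighborhood of $S$, the bundle $L$ is the flat line bundle with monodromy $\chi$.
\end{lem}
\begin{proof}
At a point of $S^{\log}$, the fiber of $H$ carries a limit mixed Hodge structure $(W,F,\bar F)$, which depends on local coordinates through $\exp(\sum c_iN_i)$. Put
\[J_p=\sum_kW_k\cap\bar F^{\,k-p}.\]
This is the sum of the pieces of the Deligne splitting with first index at most $p$. Hence $J_p$ is complementary to $F^{p+1}$, and $N_iJ_p\subset J_{p-1}$. In particular $J$ does not depend on the coordinates.

We show that $J$ is flat along every curve $C\to S$. On $C^\circ$, the operator $\nabla^{1,0}$ preserves $W$ and $\bar F$. Since $\bar F$ is flat on $\gr^W$, transversality gives
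\[\nabla^{0,1}(W_k\cap\bar F^q)\subset W_k\cap\bar F^q+W_{k-1}\cap\bar F^{q-1}.\]
So $J$ is flat over $C^\circ$.

Let $t$ be a coordinate at a point of $C\bs C^\circ$. The branches of $D$ there that do not contain the image of $C$ have equations pulling back to $t^{m_i}v_i(t)$, with $v_i$ a unit. Put $N=\sum m_iN_i$. By the nilpotent orbit theorem,
\[\bar F(t)=\exp\bigl(\overline{\ell(t)}N\bigr)\bar F'(t),\qquad \ell(t)=\frac{\log t}{2\pi\sqrt{-1}},\]
where $\bar F'$ is continuous at $0$ and $\bar F'(0)$ is a limit filtration at the special point. The flat filtration $J$ is invariant under local monodromy, hence under $N$. So it can be computed from $\bar F'(t)$ in place of $\bar F(t)$. The dimensions of $W_k\cap\bar F'^q(t)$ are constant by \S\ref{sec:boundary}. Letting $t\to0$ shows that $J$ is flat at the special point too.

Since $S$ is locally connected by curves, the $J_p$ are local subsystems on $S^{\log}$. They extend to $T\bs D$ for a regular neighborhood $T$ of $S$. After shrinking $T$, their Deligne extensions are complementary to the $F^{p+1}\cH$. The quotient $J_p/J_{p-1}$ has trivial local monodromy, so
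\[\gr_F^p\cH|_T\cong(J_p/J_{p-1})\otimes\cO_T .\]
The weight-graded pieces of $J_p/J_{p-1}$ are the $I^{p,q}$. Taking determinants proves the lemma.
\end{proof}

\subsection{Combinatorial monodromy}
The next proof combines a duality argument from \cite{GGR,BFMT} with Galois conjugation of Higgs bundles, a device that goes back to Simpson \cite{Sim92}.

\begin{lem}
The character $\chi$ has finite order, bounded in terms of $\rk H$.
\end{lem}
\begin{proof}
By Proposition \ref{prop:H}(1), each value of $\chi$ is an algebraic unit of degree at most $(\rk H)!$. By Kronecker's theorem, it suffices to show that all its conjugates have absolute value one.

Choose a connected projective nodal curve $C\to S$ that is surjective on fundamental groups \cite[Lemma 3.14]{BFMT}. On each normalized component, $\gr^WH$ has finite monodromy. So some power $\chi^e$ is a character of the dual graph of $C$. Its values are the gluing constants of the line bundle $L^e|_C$, which is trivial on the normalization.

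Let $(E,\theta)$ be the graded Higgs bundle of $H$, and put
\[M=\bigotimes_k(\det\gr_k^WE|_C)^k .\]
By Proposition \ref{prop:H}(1), each $\det\gr_k^WH$ has monodromy in $\{\pm1\}$. So $M^2$ is trivial.

Let $\sigma\in\Aut(\C)$. Polystability and the vanishing of Chern classes are preserved by $\sigma$. By Theorem \ref{NAH}, $(E,\theta)^\sigma$ is therefore the graded Higgs bundle of a variation $H_\sigma$ on $U^\sigma$ with unipotent local monodromy. Its Griffiths bundle is $L^\sigma$, which has degree zero on $C^\sigma$. So $H_\sigma$ has its own local systems $I_\sigma^{p,q}$ on $C^\sigma$, unitary on the normalized components.

Both $L$ and $M$ are defined algebraically from $(E,\theta)$. Hence $L^\sigma|_{C^\sigma}$ and $M^\sigma$ are the flat bundles with characters
\[\chi_\sigma=\prod(\det I_\sigma^{p,q})^p,\qquad\mu_\sigma=\prod(\det I_\sigma^{p,q})^{p+q}.\]
A line bundle on a nodal curve has at most one flat structure that is unitary on the normalized components. It follows that $\mu_\sigma^2=1$, and that $\chi_\sigma^e=\sigma\circ\chi^e$ on the dual graph.

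The flat hermitian form of $H_\sigma$ pairs $I_\sigma^{p,q}$ perfectly with $I_\sigma^{-q,-p}$ over all of $C^\sigma$. Thus $\lambda_{p,q}=\log|\det I_\sigma^{p,q}|$ satisfies $\lambda_{p,q}=-\lambda_{-q,-p}$. This gives $\sum p\lambda_{p,q}=\sum q\lambda_{p,q}$, and so
\[|\chi_\sigma|^2=|\mu_\sigma|=1 .\]
Therefore $|\sigma\circ\chi^e|=1$ for every $\sigma$.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}\label{sec:proofmain}
A fibration between normal projective varieties is determined by the curves it contracts, which gives uniqueness. If the local monodromy is unipotent, $\Lambda$ is semiample by Theorem \ref{criterion} and Propositions \ref{prop:closed} and \ref{prop:frame}. By Proposition \ref{prop:H}(2), the associated fibration contracts exactly the null curves.

In general, a neat normal subgroup of finite index in the monodromy group gives a finite \'etale Galois cover $U'\to U$ on which the local monodromy is unipotent. Let $G$ be its group. Choose an equivariant projective log smooth compactification $X'$ of $U'$ mapping to $X$. By uniqueness, $G$ acts on $X'^{\BB}_V$. Curves contracted by $X'\to X$ are null, so we obtain a morphism $X\to X'^{\BB}_V/G$. By Lemma \ref{lem:funct} it contracts exactly the null curves. Its Stein factorization is the required fibration.\qed

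\section{Baily--Borel compactifications}\label{sec:BB}

\subsection{Construction}
Let $Y$ be a normal variety. Choose a projective log smooth pair $(X,D)$ with a proper birational morphism $U\to Y$. A local system on $Y$ is \emph{quasi-unipotent at infinity} if its pullback to $U$ has quasi-unipotent local monodromy. This is independent of $(X,D)$ and is preserved by pullback. We call a set $\Sigma$ of such local systems \emph{large} if, on every smooth connected curve mapping nonconstantly to $Y$, some member of $\Sigma$ has monodromy that is not virtually unipotent.

\begin{thm}\label{thm:BB}
If $\Sigma$ is large, $Y$ has a normal projective compactification $Y_\Sigma^{\BB}$ with the following properties.
\begin{enumerate}
\item $U\to Y$ extends to a morphism $X\to Y_\Sigma^{\BB}$ that contracts exactly the curves null for every member of $\Sigma$.
\item Let $\Theta$ be a complex manifold with a simple normal crossing divisor $D_\Theta$. A holomorphic map $g:\Theta\bs D_\Theta\to Y$ that extends meromorphically to $\Theta\dashrightarrow Y_\Sigma^{\BB}$ extends holomorphically.
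\item Let $\Sigma'$ be large on a normal variety $Y'$. Every morphism $f:Y'\to Y$ with $f^*\Sigma\subset\Sigma'$ extends to $Y'^{\BB}_{\Sigma'}\to Y_\Sigma^{\BB}$.
\end{enumerate}
\end{thm}

\begin{proof}
By noetherianity, there is a finite product of the morphisms $X\to X_V^{\BB}$, $V\in\Sigma$, whose fibers are contracted by all of them. Let $X\to Y_\Sigma^{\BB}$ be its Stein factorization. Curves in the fibers of $U\to Y$ are null, so we obtain a morphism $Y\to Y_\Sigma^{\BB}$. It is quasifinite because $\Sigma$ is large. The fibration $X\to Y_\Sigma^{\BB}$ is then birational, and $Y\to Y_\Sigma^{\BB}$ is an open immersion by Zariski's main theorem. This proves (1).

For (2) we may assume that $\Theta$ is a polydisk and $D_\Theta$ a union of coordinate hyperplanes. By normality, it suffices to show that the closure of the graph of $g$ is finite over $\Theta$. Suppose that one of its fibers contains a curve $C_0$.

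Take a component dominating $\Theta$ of the closure of $(\Theta\bs D_\Theta)\times_YU$ in $\Theta\times X$. Let $(\Theta',D')$ be a log resolution of it, with $D'$ containing the preimages of $D_\Theta$ and $D$. There is a compact curve $C\subset\Theta'$ mapping onto $C_0$.

For $V\in\Sigma$, the monodromy on $\Theta'\bs D'$ factors through the abelian group $\pi_1(\Theta\bs D_\Theta)$. Each generator acts quasi-unipotently, since a general transverse disk lifts to $X$ after a ramified cover. So the monodromy is virtually unipotent, and $C$ is null. By Lemma \ref{lem:funct} and (1), $C$ maps to a point of $Y_\Sigma^{\BB}$. This contradicts the choice of $C_0$.

For (3), let $(X',D')$ be a model of $Y'$. Choose a projective log smooth pair $X''$ with a surjection to $X'$ and a compatible morphism to $X$. A curve in $X''$ contracted in $Y'^{\BB}_{\Sigma'}$ is null for $f^*\Sigma$, so it is contracted in $Y_\Sigma^{\BB}$. The closure of the graph of $f$ is therefore finite and birational over the normal variety $Y'^{\BB}_{\Sigma'}$, hence isomorphic to it.
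\end{proof}

By (3), the compactification does not depend on $(X,D)$.

\subsection{Proof of Theorem \ref{main1} and Corollary \ref{borel}}
We first check that (a) implies (b). On a smooth curve, a variation is a direct sum of irreducible variations tensored with constant Hodge structures \cite[1.12--1.13]{Del}. If its monodromy is virtually solvable, the irreducible factors have rank one after a finite \'etale cover. The period map is then constant.

Assume (b), for a local system $V$ of rank $r$. Let $\Sigma$ be the set of all local systems on $Y$ that are quasi-unipotent at infinity. We claim that $\Sigma$ is large.

Otherwise there is a smooth curve $C$ mapping nonconstantly to $Y$ on which every member of $\Sigma$ is virtually unipotent. By Jordan's theorem, each member of rank $r$ is triangularizable on a subgroup of $\pi_1(C)$ whose index is bounded in terms of $r$. The intersection $\Pi$ of all subgroups with index at most this bound has finite index, because $\pi_1(C)$ is finitely generated.

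Being triangularizable on $\Pi$ is a closed condition on $\operatorname{Hom}(\pi_1(Y),\GL_r)$. For a normal variety $Y$, Esnault--Kerz \cite{EK} prove that the representations quasi-unipotent at infinity are Zariski dense in this space. So $V$ is triangularizable on $\Pi$, contrary to (b).

Now put $\overline Y=Y_\Sigma^{\BB}$. Theorem \ref{main1} follows from parts (2) and (3) of Theorem \ref{thm:BB}. In case (a), every holomorphic map from a punctured polydisk to $Y$ extends meromorphically by Deng's theorem \cite{Deng}, applied to a resolution of the Zariski closure of its image. So part (2) also gives Corollary \ref{borel}.\qed

\subsection{Examples and counterexamples}

\begin{eg}\label{eg:discrete}
Let $U_1,U_2$ be the two real variations of rank two on a Hilbert modular surface of neat level. The monodromy of $U_1^{\oplus2}\oplus U_2$ is discrete. Its Griffiths bundle is the product of the Griffiths bundle of $U_1\oplus U_2$ and the Hodge bundle of $U_1$. On the cycle of rational curves over a cusp, both factors have degree zero. The first is torsion and the second is not \cite[Example 4.6]{BFMT}. So the product is not semiample.
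\end{eg}

\begin{eg}
In Theorem \ref{main1}(b), infinite monodromy on every curve would not be enough. The variety $\mathbb G_m$ has a rank one local system of infinite order. But the map $(x,y)\mapsto x/y$ from $\mathbb G_m^2$ to $\mathbb G_m$ does not extend to a morphism from $\mathbb A^2$ to any compactification.
\end{eg}

\begin{eg}\label{eg:normal}
Theorem \ref{main1} fails without normality. Let $B$ be a compact Shimura curve of neat level, with its rank two variation $V_B$. Let $p,q:C\to B$ be a Hecke correspondence such that the two conjugate lattices generate a dense subgroup. Then $p^*V_B\cong q^*V_B$, and a morphism from $C$ that factors through both $p$ and $q$ is constant.

Embed $C$ in $\mathbb P^{n-1}$ so that it lies in no coordinate hyperplane. Let $B'=(\mathbb A^1\bs\{0,1\})^n$, with the sum of the Legendre variations. Let $S$ be the intersection of $B'$ with the affine cone over $C$, and $\pi:S\to C$ the projection. Fix distinct points $b_1,b_2\in B$. Form $Y$ from $B\times B'\times B$ by gluing two disjoint closed copies of $S$:
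\[(p\pi(s),s,b_1)\sim(q\pi(s),s,b_2).\]
The sum of the variations on the three factors has isomorphic restrictions to the two copies. So it descends to $Y$, and its period map has discrete fibers.

Suppose that $Y$ had a compactification $\overline Y$ with the extension property. We would get a morphism $f:B\times(\mathbb P^1)^n\times B\to\overline Y$. Letting $s$ tend to the vertex of the cone gives $f(p(c),0,b_1)=f(q(c),0,b_2)$ for all $c\in C$. Hence $f$ contracts $B\times\{0\}\times\{b_1\}$. By rigidity it also contracts the nearby copies of $B$. This is impossible, because $B\times B'\times B\to Y$ is finite.
\end{eg}

\appendix
\section{Proof of the semiampleness criterion}\label{app}

We prove Theorem \ref{criterion}. As in \cite{HLS}, the argument is an induction through nonreduced schemes, of the kind introduced by Keel \cite{Keel}.

A \emph{gluing datum} is a pair of finite morphisms $p,q:W\rightrightarrows Z$ of affine schemes of finite type. Its \emph{orbits} are the classes of closed points under the equivalence relation generated by $p(w)\sim q(w)$. A function $f$ on $Z$, or on the completion of $Z$ along a finite orbit, is \emph{invariant} if $p^*f=q^*f$. The datum is \emph{good} if:
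\begin{itemize}
\item all orbits are finite; and
\item every subvariety of $Z$ has a Zariski dense set of smooth points at which the differentials of invariant formal functions span its cotangent space.
\end{itemize}

\begin{lem}\label{lem:glue}
For a good datum, $\cO(Z)$ is integral over the ring of invariants.
\end{lem}
\begin{proof}
We use induction on $\dim W$. First note that we may glue in stages. Suppose that $W'\to W$ is finite and that the conclusion holds for $W'\rightrightarrows Z$. Its invariants are finitely generated by the Artin--Tate lemma; write them as $\cO(Z')$. By flatness of completion, the fibers of $Z\to Z'$ are the $W'$-orbits, and the complete local rings of $Z'$ consist of the $W'$-invariant formal functions. So $W\rightrightarrows Z'$ is good and has the same invariants as $W\rightrightarrows Z$.

Suppose that $W$ is reduced. Normalizing and gluing in stages, we may assume that it is normal and irreducible. The ideal of $p(W)\cup q(W)$ consists of invariants, so we may replace $Z$ by this reduced subscheme. Let $E\subset Z$ and $E'\subset Z^\nu$ be the conductor subschemes of its normalization. The datum $W\sqcup E'\rightrightarrows Z^\nu\sqcup E$ is good and has the same invariants.

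We glue along $W$ first. Since orbits are finite, composing $W$ and its transpose produces only finitely many irreducible correspondences of top dimension. For $f\in\cO(Z^\nu)$, consider the polynomial $\prod_y(t-f(y))$, where $y$ runs over the $W$-orbit of a very general point. Its coefficients are invariant rational functions. They are integral, hence regular, so $f$ is integral over the $W$-invariants. It remains to glue along $E'$, which has smaller dimension.

For general $W$, filter the nilradical and glue in stages. We may then assume that $p^*-q^*$ is a derivation $\delta:\cO(Z)\to N$, where $N$ is a finite module killed by the ideal $I$ of a subvariety $Z_0$ with $\dim Z_0\le\dim W$. The ideal $I^2$ consists of invariants, and $\delta(I)$ is a submodule. The image of the invariants in $\cO(Z_0)$ is the kernel of $\bar\delta:\cO(Z_0)\to N/\delta(I)$. It suffices to show that $\cO(Z_0)$ is integral over this kernel.

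Let $N_0$ be the module generated by the image of $\bar\delta$. By goodness, it vanishes at the generic point of $Z_0$. So $\bar\delta$ defines a good datum
\[\Spec\bigl(\cO(Z_0)/\operatorname{Ann}N_0\oplus N_0\bigr)\rightrightarrows Z_0\]
of smaller dimension, and the induction hypothesis applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Replace $\Lambda$ by $\Lambda^a$. We show by induction on $\dim S$ that $\Lambda$ is semiample on every projective scheme $S$ mapping to $X$.

Suppose first that $S$ is a normal variety. If $\Lambda$ is big on $S$, use Fujita vanishing to write $\Lambda^m\cong A(E)$, with $E$ effective, $A$ very ample, and $H^1(A\otimes\Lambda^k)=0$ for all $k\ge0$. Sections of $\Lambda^{m+k}$ then lift from $E$, where $\Lambda$ is semiample by induction. So $\Lambda$ is semiample.

If $\Lambda$ is not big, then by (2) there is a normal alteration $S'\to S$ with a fibration $S'\to B$ whose fibers are curves of degree zero. By (3), $\Lambda$ descends to $B$. It is semiample on a multisection by induction. Semiampleness descends along proper surjections onto normal varieties, so $\Lambda$ is semiample on $B$, on $S'$, and on $S$.

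Write $R(S)=\bigoplus_{k\ge0}H^0(S,\Lambda^k)$. A general $S$ is reached from normal varieties by two kinds of steps.
\begin{itemize}
\item $S$ is reduced, with conductor subschemes $E\subset S$ and $E'\subset S^\nu$. Put $S'=S^\nu\sqcup E$. Then $R(S)$ is the equalizer of $R(S')\rightrightarrows R(E')$.
\item $S'\subset S$ has square-zero ideal $J$. Then the image of $R(S)$ in $R(S')$ is the kernel of the derivation $R(S')\to\bigoplus_kH^1(J\otimes\Lambda^k)$.
\end{itemize}
In both cases we may assume that $\Lambda$ is semiample on $S'$. We obtain a gluing datum on $Z=\Spec R(S')$. If it is good, then $R(S')$ is integral over $R(S)$ by Lemma \ref{lem:glue}, and $\Lambda$ is semiample on $S$.

Let $P=\Spec_X\bigoplus_{k\in\Z}\Lambda^k$. By (1) and (3), $X$ is covered by $\sim$-saturated open sets $T_i$ with frames $\sigma_i$ of $\Lambda$. We view the frames as functions on $P|_{T_i}$. Their level sets over equivalence classes are compact and partition $P$.

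The scheme $P\times_XS'$ maps by a fibration onto the complement of the vertices of $Z$. Each orbit there lies in the image of the preimage of a single level set, so it is finite. By the theorem on formal functions, the $\sigma_i$ give invariant formal functions along it.

Finally, let $Z_0\subset Z$ be a subvariety that is not a vertex. Let $Z_1$ be the closure of its image in $\Proj R(S')$, of dimension $d$. Choose a smooth projective $Z_2\to S'$ that is generically finite onto $Z_1$. The class $c_1(\Lambda)^d\in H^d(Z_2,\Omega^d)$ is nonzero. Up to a constant, it is represented by the \v Cech cocycle
\[d\log(\sigma_{i_1}/\sigma_{i_0})\wedge\dots\wedge d\log(\sigma_{i_d}/\sigma_{i_{d-1}}).\]
So some $\sigma_{i_0},\dots,\sigma_{i_d}$ are local coordinates on the cone over a nonempty analytic open subset of $Z_1$. Their differentials span the cotangent space of $Z_0$ at a Zariski dense set of points. The datum is therefore good.
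\end{proof}

\begin{thebibliography}{BDDM22}
\bibitem[BB66]{BB} W. Baily and A. Borel, \emph{Compactification of arithmetic quotients of bounded symmetric domains}, Ann. of Math. 84 (1966).
\bibitem[BBT24]{BBT} B. Bakker, Y. Brunebarbe and J. Tsimerman, \emph{The linear Shafarevich conjecture for quasiprojective varieties and algebraicity of Shafarevich morphisms}, arXiv:2408.16441.
\bibitem[BFMT25]{BFMT} B. Bakker, S. Filipazzi, M. Mauri and J. Tsimerman, \emph{Baily--Borel compactifications of period images and the b-semiampleness conjecture}, arXiv:2508.19215.
\bibitem[Bor72]{Bor} A. Borel, \emph{Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem}, J. Differential Geom. 6 (1972).
\bibitem[BDDM22]{BDDM} D. Brotbek, G. Daskalopoulos, Y. Deng and C. Mese, \emph{Pluriharmonic maps into buildings and symmetric differentials}, arXiv:2206.11835.
\bibitem[Bru23]{Bru} Y. Brunebarbe, \emph{Existence of the Shafarevich morphism for semisimple local systems on quasi-projective varieties}, arXiv:2305.09741.
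\bibitem[CK82]{CK} E. Cattani and A. Kaplan, \emph{Polarized mixed Hodge structures and the local monodromy of a variation of Hodge structure}, Invent. Math. 67 (1982).
\bibitem[CKS86]{CKS} E. Cattani, A. Kaplan and W. Schmid, \emph{Degeneration of Hodge structures}, Ann. of Math. 123 (1986).
\bibitem[Del87]{Del} P. Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, Progr. Math. 67 (1987).
\bibitem[Den23]{Deng} Y. Deng, \emph{Big Picard theorems and algebraic hyperbolicity for varieties admitting a variation of Hodge structures}, \'Epijournal G\'eom. Alg\'ebrique 7 (2023).
\bibitem[DY23]{DY} Y. Deng and K. Yamanoi, with an appendix joint with L. Katzarkov, \emph{Reductive Shafarevich conjecture}, arXiv:2306.03070.
\bibitem[EK23]{EK} H. Esnault and M. Kerz, \emph{Local systems with quasi-unipotent monodromy at infinity are dense}, Israel J. Math. 257 (2023).
\bibitem[Eys04]{Eys} P. Eyssidieux, \emph{Sur la convexit\'e holomorphe des rev\^etements lin\'eaires r\'eductifs d'une vari\'et\'e projective alg\'ebrique complexe}, Invent. Math. 156 (2004).
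\bibitem[GGR]{GGR} M. Green, P. Griffiths and C. Robles, \emph{Period maps at infinity}, preprint.
\bibitem[Gri70]{Gri} P. Griffiths, \emph{Periods of integrals on algebraic manifolds, III}, Publ. Math. IH\'ES 38 (1970).
\bibitem[GS92]{GS} M. Gromov and R. Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES 76 (1992).
\bibitem[HLS26]{HLS} Z. Hu, K. Liu and Y. Shen, \emph{Semiampleness of Hodge line bundles and b-semiampleness of the moduli part}, arXiv:2611.12744.
\bibitem[JZ00]{JZ} J. Jost and K. Zuo, \emph{Harmonic maps into Bruhat--Tits buildings and factorizations of $p$-adically unbounded representations of $\pi_1$ of algebraic varieties, I}, J. Algebraic Geom. 9 (2000).
\bibitem[Kas86]{Kas} M. Kashiwara, \emph{A study of variation of mixed Hodge structure}, Publ. RIMS 22 (1986).
\bibitem[Kat97]{Kat} L. Katzarkov, \emph{On the Shafarevich maps}, Proc. Sympos. Pure Math. 62 (1997).
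\bibitem[Kee99]{Keel} S. Keel, \emph{Basepoint freeness for nef and big line bundles in positive characteristic}, Ann. of Math. 149 (1999).
\bibitem[Moc02]{Moc02} T. Mochizuki, \emph{Asymptotic behaviour of tame nilpotent harmonic bundles with trivial parabolic structure}, J. Differential Geom. 62 (2002).
\bibitem[Moc06]{Moc06} T. Mochizuki, \emph{Kobayashi--Hitchin correspondence for tame harmonic bundles and an application}, Ast\'erisque 309 (2006).
\bibitem[Moc07]{Moc07} T. Mochizuki, \emph{Asymptotic behaviour of tame harmonic bundles and an application to pure twistor $D$-modules, I and II}, Mem. Amer. Math. Soc. 185 (2007).
\bibitem[Mok12]{Mok} N. Mok, \emph{Projective algebraicity of minimal compactifications of complex-hyperbolic space forms of finite volume}, Progr. Math. 296 (2012).
\bibitem[Sch73]{Sch} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).
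\bibitem[Sim90]{Sim90} C. Simpson, \emph{Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. 3 (1990).
\bibitem[Sim92]{Sim92} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).
\bibitem[SY82]{SY} Y.-T. Siu and S.-T. Yau, \emph{Compactification of negatively curved complete K\"ahler manifolds of finite volume}, Ann. of Math. Stud. 102 (1982).
\end{thebibliography}
\end{document}
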